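\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
 \newtheorem{thm}{Theorem}[section]
 \newtheorem{lem}[thm]{Lemma}
 \newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
 \newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\aut}{{\rm Aut}}
\newcommand{\comm}{{\rm Comm}}
\newcommand{\cal}{\mathcal}
\newcommand{\e}{\epsilon}

\begin{document}

\title{Free Burnside groups and coupling rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n$ be odd and sufficiently large.
We prove that every countable group measure equivalent to the free Burnside group $B(m,n)$ is virtually isomorphic to it, and that all finitely generated subgroups of $B(m,n)$ have the same property.
We deduce orbit equivalence superrigidity for all their free ergodic actions, and show that measure equivalence determines $m$ and $n$.
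These results follow from a cocycle superrigidity theorem whose source of rigidity is the law $x^n=1$.
\end{abstract}

\maketitle

\section{Introduction}

Two countable groups are {\it measure equivalent (ME)} if they have commuting measure-preserving actions on a standard $\sigma$-finite measure space, each with a fundamental domain of finite positive measure.
Such a space is called a {\it coupling}.
A group $\Gamma$ is {\it ME rigid} if every countable group ME to it is virtually isomorphic to it, that is, isomorphic up to finite index subgroups and finite kernels.
After Furman's work on higher rank lattices \cite{furman-mer}, Kida proved ME rigidity for mapping class groups \cite{kida-mer} and for certain amalgamated free products \cite{kida-ama}.
In \cite{kida-exa} he showed that coupling rigidity of amalgams, the main step towards such results, can be obtained from chains of commuting subgroups in place of property (T).
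Later examples of ME rigid groups include surface braid groups \cite{ck}, ${\rm Out}(F_N)$ with $N\geq 3$ \cite{gh} and Higman groups on at least five generators \cite{hh}.
All these proofs recognize, inside a measured groupoid, subgroups that have property (T) or infinite amenable subgroups with large normalizers.

This paper concerns groups which have no infinite amenable subgroup at all.
Let $B(m,n)$ be the {\it free Burnside group}, the quotient of the free group of finite rank $m\geq 2$ by all $n$-th powers.
For large odd $n$, this group is non-amenable \cite{adian}, its centralizers are finite, and each of its non-cyclic subgroups contains $B(\infty,n)$ (\cite{ivanov}, \cite{atabekyan}).
It fails to have property (T) for many $n$ \cite{osajda}.
Feldkamp and Kionke \cite{fk} showed that its first $\ell^2$-Betti number vanishes for large prime $n$.
Donoso-Echenique and Silva \cite{ds} recently showed that it has cost one for all large odd $n$.
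They asked whether two non-isomorphic infinite free Burnside groups can be orbit equivalent \cite[Question 1.1]{ds}, and noted that this is unknown even for Bernoulli shifts.

We determine all groups that are ME to $B(m,n)$.
Throughout the paper, $n_0$ is a sufficiently large absolute constant, $n\geq n_0$ is odd and $m\geq 2$.

\begin{thm}\label{thm-me}
Let $\Gamma$ be $B(m,n)$ or any infinite finitely generated subgroup of it.
\begin{enumerate}
\item[(i)] $\Gamma$ is coupling rigid with respect to its abstract commensurator, and $B(m,n)$ is coupling rigid with respect to its automorphism group (see Definition \ref{defn-coup}).
\item[(ii)] $\Gamma$ is ME rigid.
\item[(iii)] If $m'\geq 2$ and $n'\geq n_0$ is odd, then $B(m,n)$ and $B(m',n')$ are ME only when $(m,n)=(m',n')$.
\end{enumerate}
\end{thm}

Assertion (iii) answers the above question for large odd exponents.
It contrasts with the fact that the free groups of finite rank at least two are all ME to each other.
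To our knowledge, no infinite group satisfying a law was previously known to be ME rigid.

Two essentially free, ergodic, probability-measure-preserving (p.m.p.)\ actions are {\it orbit equivalent (OE)} if their orbit equivalence relations are isomorphic, and {\it weakly orbit equivalent (WOE)} if this holds after restriction to sets of positive measure.
They are {\it conjugate} if they are isomorphic along an isomorphism of the acting groups.
They are {\it virtually conjugate} if they are induced from actions of finite index subgroups which become conjugate after dividing by finite normal subgroups.

\begin{thm}\label{thm-oe}
Let $\Gamma$ be as in Theorem \ref{thm-me}, and suppose that a free ergodic p.m.p.\ action of $\Gamma$ is WOE to a free ergodic p.m.p.\ action of a countable group $\Lambda$.
Then the two actions are virtually conjugate.
They are conjugate in each of the following cases:
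\begin{enumerate}
\item[(a)] The actions are OE, and every finite index subgroup of $\Gamma$ acts ergodically.
\item[(b)] $\Gamma=\Lambda=B(m,n)$.
\end{enumerate}
\end{thm}

Both theorems come from a statement on cocycles.
We let groups act on probability spaces from the right, so that a cocycle $c\colon X\times\Gamma\to B$ satisfies $c(x,gh)=c(x,g)c(xg,h)$.
We call $c$ {\it proper} if the action of $\Gamma$ on $B\times X$ given by
\[(\lambda,x)g=(\lambda c(x,g),xg)\]
has a measurable fundamental domain, possibly of infinite measure.
The cocycle of a coupling with a subgroup of $B$ is proper.

\begin{thm}\label{thm-cocycle}
Let $\Gamma$ be a countable group which satisfies the law $x^n=1$ and contains $B(2,n)$.
Let $c\colon X\times\Gamma\to B(m,n)$ be a proper cocycle over a p.m.p.\ action of $\Gamma$ on a standard probability space $(X,\mu)$.
Then there are a measurable map $\varphi\colon X\to B(m,n)$ and a $\Gamma$-invariant measurable map $x\mapsto\rho_x\in{\rm Hom}(\Gamma,B(m,n))$ such that
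\[c(x,g)=\varphi(x)\rho_x(g)\varphi(xg)^{-1}\quad\text{for all }g\in\Gamma\text{ and a.e.\ }x\in X.\]
In particular, if the action is ergodic, then $c$ is cohomologous to a homomorphism.
\end{thm}

No integrability or mixing is assumed.
The idea of the proof is as follows.
Take a long element $a\in\Gamma$ and a short random element $v$.
The cocycle sends the relation $(av)^n=1$ to a closed polygon with $n$ sides in the Cayley graph of $B(m,n)$.
Non-amenability implies that no side can be used to predict a portion of another.
A side therefore cannot follow a defining relator $A^n$ for more than one period, unless that relator is irrelevant to closing the polygon.
As there are only $n$ sides, each of them covers exactly one period of a single relator, and so all sides are congruent.
It follows that the shape of $c(x,a)$ is nearly invariant in $x$.
The elements realizing these congruences make up the homomorphism $\rho_x$.

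The paper is arranged as follows.
Section \ref{sec-cycles} extracts the metric facts that we need from Ol'shanskii's theory of graded diagrams \cite{ol}.
Section \ref{sec-vectors} attaches $\ell^2$-vectors to geodesics, which allows us to use non-amenability.
Section \ref{sec-polygons} contains the theorem on polygons, and Section \ref{sec-proper} applies it to cocycles.
Theorem \ref{thm-cocycle} is proved in Section \ref{sec-super}, and Theorems \ref{thm-me} and \ref{thm-oe} in Section \ref{sec-coup}.


\section{Cycles in the Cayley graph}\label{sec-cycles}

Put $B=B(m,n)$.
We write $d$ for the metric of its standard Cayley graph, $|g|=d(1,g)$ for $g\in B$, and $|q|$ for the length of a path $q$.

\subsection{Graded diagrams}

We use the presentation of $B$ from \cite[\S 18]{ol}.
Its relators are the words $A^n$, where $A$ runs through the {\it periods}.
Let $G(i)$ be defined by the relators with $|A|\leq i$.
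A word is {\it simple in rank $i$} if it is not conjugate in $G(i)$ to a power of a shorter word or of a period of length at most $i$.
The periods of length $i+1$ form a maximal set of words of that length which are simple in rank $i$ and pairwise non-conjugate in $G(i)$ up to inversion.

A {\it cycle} is a closed path $C$ labelled by a relator $A^n$, with its base point and orientation forgotten.
We denote its arc-length metric by $d_C$.
A conjugate of $A$ rotates $C$ through the length $|C|/n$.

The book \cite{ol} uses small parameters $\alpha\gg\beta\gg\gamma\gg\delta\gg\zeta\gg 1/n$, each of which may be chosen as small as desired in terms of the preceding ones.
A cell labelled by $A^n$ has {\it rank} $|A|$, and certain sections of the contour of a diagram are called {\it smooth} of a given rank.
We need only the following facts.
Diagrams in them are reduced disc diagrams, which are A-maps by Lemma 19.4 of \cite{ol}, and all numbers refer to that book.

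\begin{enumerate}
\item[(O1)] Suppose that some sections of a closed path are arcs of cycles.
After replacing them by reduced paths with the same ends in the same cycles, the closed path bounds a diagram in which each is smooth of rank the length of its period (Lemmas 13.3 and 19.5).
No replacement is needed for a cycle at least twice as long as the closed path (Corollary 17.1).
A geodesic section is smooth of any large rank, an arc of a cell of rank $k$ is smooth of rank $k$ in a subdiagram not containing the cell, and smoothness passes to subpaths and subdiagrams (Lemma 15.1).
\item[(O2)] If the contour is $qt$ with $q$ smooth, then $(1-\beta)|q|\leq|t|$ (Theorem 17.1).
\item[(O3)] If a diagram of positive rank has its contour divided into at most four sections, then it has a cell $\Pi$ with disjoint contiguity subdiagrams, at most one to each section, whose arcs on $\Pi$ have total length more than $(1-\gamma)|\partial\Pi|$ (Corollary 16.1).
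Each of them is bounded by its arc on $\Pi$, a subpath of the section, and two paths shorter than $\zeta|\partial\Pi|$ (Lemma 15.3).
\item[(O4)] Let the contour be $p_1q_1p_2q_2$, where $q_1$ and $q_2$ are smooth, the smaller of their ranks is $k$, and both have length at least $T=\gamma^{-1}(|p_1|+|p_2|+k)$.
Then two paths from $q_1$ to $q_2$ shorter than $\alpha k$ cut out a subdiagram of rank less than $k$ which contains all but at most $T$ edges of each $q_i$ (Lemmas 17.4 and 17.5).
\item[(O5)] Let a diagram over $G(i)$ have contour $p_1q_1p_2q_2$, where the labels of $q_1$ and $q_2^{-1}$ are periodic with periods $A$ and $A'$ simple in rank $i$, and $|A|\leq|A'|$.
If $|p_1|,|p_2|<\alpha|A|$ and $|q_1|,|q_2|>\delta^{-1}|A'|$, then $A'$ is conjugate to $A^{\pm1}$ in $G(i)$.
If moreover $A'$ is the word $A^{\pm1}$, then $q_1$ and $q_2$ are $A$-compatible, so that their images in the Cayley graph lie on one path labelled by a power of $A$ (Lemma 18.8).
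\item[(O6)] Conjugate elements $g,h\in B$ are conjugate by an element of length at most $|g|+|h|$ (Lemma 18.4).
The centralizer of a non-trivial element is cyclic of order $n$, and finite subgroups are cyclic (Theorems 19.5 and 19.6).
\end{enumerate}

By (O6), a subset of $B$ with more than $n$ elements has trivial centralizer and generates an infinite group.
The next proposition translates the other facts into metric terms, and diagrams will not appear after its proof.
Fix $\e=10^{-6}$.

\begin{prop}\label{prop-metric}
There is $\theta\in(0,\e)$ such that the following assertions hold for all sufficiently large odd $n$.
\begin{enumerate}
\item[(i)] Every cycle $C$ is embedded, and $d\geq(1-\e)d_C$ on $C$.
A geodesic with ends within $|C|/n$ of vertices $x,y\in C$ is at Hausdorff distance at most $\theta|C|$ from a path in $C$ joining $x$ and $y$.
\item[(ii)] Let $C$ and $C'$ be cycles with $|C|\leq|C'|\leq2|C|$.
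If two vertices of $C$ at distance at least $|C|/20$ both lie within $10\theta|C|$ of $C'$, then $C=C'$.
\item[(iii)] Let $q_1s_1\cdots q_rs_r$, $r\leq4$, be a closed path whose label is not freely trivial.
Assume that each $q_i$ is a geodesic, or an arc of a cycle at least twice as long as the closed path.
Then there are a cycle $C$ and non-overlapping arcs $I_1,\ldots,I_r$ of $C$, some possibly absent, of total length at least $(1-\e)|C|$, such that for each $I_i$ present:
\begin{enumerate}
\item[(a)] the ends of $I_i$ are within $\theta|C|$ of the respective ends of a subpath of $q_is_i$ of length at least $|I_i|-\e|C|$;
\item[(b)] if $|s_i|\leq|C|/n$, then $|I_i|\leq(1/2+\e)|C|$, and $I_i$ is at Hausdorff distance at most $\theta|C|$ from a subpath of $q_i$.
\end{enumerate}
\item[(iv)] For $s\in B\setminus\{1\}$ and $x,y\in B$, we have $d(x,y)\leq4n\max\{d(x,sx),d(y,sy)\}$.
\end{enumerate}
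\end{prop}

\begin{proof}
Take $\alpha\ll\e$ and $\theta=\gamma^2$, and write $k=|C|/n$.
Consider first a diagram with contour $p_1q_1p_2q_2$, where $q_1$ is smooth of rank $k$, $q_2$ is smooth and $|p_1|,|p_2|\leq2\zeta|C|$.
Transfer the first $k$ edges of $q_1$ to $p_1$, apply (O4), cut along the first of the two paths it provides, and repeat on the remainder.
When (O4) no longer applies, one of the two smooth sides is short, and then so is the other by (O2).
The diagram is thus cut into parts of perimeter $O(\zeta|C|/\gamma)$, each meeting both $q_1$ and $q_2$.
As $\zeta\ll\gamma^3$, we get
\begin{equation}\label{eq-strip}
\text{$q_1$ and $q_2$ are at Hausdorff distance at most $\theta|C|$.}
\end{equation}

For (i), apply (O1) to an arc of $C$ and the geodesic, joined at their ends by shortest paths.
Then use (O2) and \eqref{eq-strip}.

For (ii), (O1) gives a diagram with smooth sides on $C$ and $C'$, both of length at least $|C|/21$, and two other sides of length at most $10\theta|C|$.
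By (O4) it has a subdiagram of rank less than $k$ with long sides of length at least $nk/25$ and short sides shorter than $\alpha k$.
Both periods are simple in rank $k-1$ and have length at most $2k$.
By (O5) and the definition of periods they coincide, and then $C=C'$ by (O5) again.

For (iii), apply (O1) and (O3) with the sections $q_is_i$, and let $C$ be the image of $\partial\Pi$.
Assertion (a) follows from (O2) in the contiguity subdiagram.
In (b), the ends of the subpath in (a) are at distance at most $(1/2+2\zeta)|C|$, so its length is at most $(1/2+2\zeta)|C|/(1-\beta)+3k$.
Now (O2) bounds $|I_i|$.
Attaching the portion of $s_i$ to a short side of the subdiagram, we may apply \eqref{eq-strip}.

For (iv), let $D$ be the maximum in question and put $g=x^{-1}sx$.
By the definition of periods and induction on length, $g=zA^tz^{-1}$ for a period $A$ with $|A|\leq D$ and $0<t<n$.
By (O6) we may assume $|z|\leq nD$, and the centralizer of $g$ is $z\langle A\rangle z^{-1}$, whose elements have length at most $3nD$.
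Also $g$ is conjugated to $y^{-1}sy$ both by $x^{-1}y$ and by an element of length at most $2D$.
Hence $|x^{-1}y|\leq3nD+2D$.
\end{proof}

\subsection{Cycles running along two paths}

Call a path {\it taut} if it is a geodesic, or an arc of a cycle $C$ of length at most $|C|/5$.
We say that a cycle $C$ {\it runs along} a path $q$ if an arc of $C$ of length at least $0.45|C|$ is at Hausdorff distance at most $\theta|C|$ from a subpath of $q$.
The following is a pointwise variant of the lemmas on narrow strips in \cite[\S 17]{ol}.

\begin{lem}\label{lem-ladder}
Let $q$ be a taut path from $x$ to $y$, let $\tau$ be a geodesic, and let $z$ be a vertex of $q$ with $|q[x,z]|\geq100d(x,\tau)$ and $|q[z,y]|\geq100d(y,\tau)$.
Then either $z\in\tau$, or some cycle $C$ with $d(z,C)\leq100|C|$ runs along both $q$ and $\tau$.
\end{lem}

\begin{proof}
Assume $z\notin\tau$ and put $h=d(\cdot,\tau)$.
Shortening $q$, we may assume that
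\begin{equation}\label{eq-min}
100h(w)>|q[w,z]|\quad\text{for every vertex $w\neq x,y$ of $q$.}
\end{equation}
Let $p_x$ and $p_y$ be shortest paths from $x$ and $y$ to $\tau$.
With $q$ and a subpath of $\tau$, they form a closed path of length at most $2.02|q|$.
It traverses an edge of $q$ at $z$ only once, so its label is not freely trivial.
Proposition \ref{prop-metric} (iii) gives a cycle $C$ and arcs $I_q,I_x,I_y,I_\tau$.

Suppose $|I_x|+|I_y|\geq0.04|C|$.
Then $|q|\geq100(|p_x|+|p_y|)\geq3.9|C|$, so $d(p_x,p_y)>|C|$, and only one of these two arcs is present, say $I_x$.
We have $h(x)\geq0.039|C|$, and $R=|q[x,z]|$ satisfies $R\geq3.9|C|$.
At least one of $I_q$ and $I_\tau$ is present, which leaves three cases.

If $I_q$ is absent, then two points of $p_x$ at distance at least $0.039|C|$ are both within $3\e|C|$ of $\tau$.
This is impossible for a shortest path to $\tau$.

If $I_\tau$ is absent, then two such points are within $3\e|C|$ of $q$.
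One of them is at a distance $t\geq0.039|C|$ from $x$, and a nearest vertex $w\in q$ satisfies $h(w)\leq h(x)-t/2$ and $|q[x,w]|\leq2t<R$.
Hence $100h(w)\leq R-50t\leq|q[w,z]|$, contrary to \eqref{eq-min}.

If both are present, then $I_q$ and $I_\tau$ are separated by an arc of length at most $\e|C|$.
So some vertex $w\in q$ has $h(w)\leq3\e|C|$ and $d(w,p_x)\leq0.51|C|$.
Then $0<|q[x,w]|\leq R/2$, and \eqref{eq-min} fails again.

Thus $|I_x|+|I_y|<0.04|C|$, and $I_q$ and $I_\tau$ both have length at least $0.45|C|$.
An inner vertex $w$ of $q$ within $\theta|C|$ of $C$ has $h(w)\leq0.51|C|$, so \eqref{eq-min} gives $d(z,C)\leq100|C|$.
\end{proof}


\section{Vectors associated to geodesics}\label{sec-vectors}

A {\it side} is a pair $s=(x,y)$ of vertices.
We put $|s|=d(x,y)$ and, for another side $s'=(x',y')$, put $d(s,s')=\max\{d(x,x'),d(y,y')\}$.
We say that $s'$ is {\it parallel} to $s$ if $|s|>0$ and $d(s,s')\leq|s|/1000$.

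The next proposition has the role that averages along geodesic rays have for trees and hyperbolic groups (see \cite[Section 3]{kida-exa} and Germain's Appendix B in \cite{ar}).
It is also related to the condition used by Ozawa \cite{ozawa}.
In $B$, a point of a geodesic can be close to cycles of arbitrarily many scales that run along the geodesic.
We deal with this by a stopping time and a Carleson-type estimate, as in harmonic analysis.

\begin{prop}\label{prop-vector}
There are a countable $B$-set $\cal M$ with finite stabilizers, a number $\kappa>0$, and an equivariant assignment of a non-negative vector $\xi(s)\in\ell^2(\cal M)$ of norm at most one to each side $s$, such that $\langle\xi(s),\xi(s')\rangle\geq\kappa$ whenever $s'$ is parallel to $s$.
\end{prop}

\begin{proof}
Implied constants in this proof depend only on $\theta$.
Let $\cal M$ consist of all vertices and all cycles, with $|P|=1$ for a vertex $P$.
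Geodesics are regarded as sets of vertices.
For a geodesic $\sigma$, put $e_\sigma(P)=d(P,\sigma)$ if $P$ is a vertex, and
\[e_\sigma(P)=|P|^{-1}\min\{\,\max(d(u,\sigma),d(v,\sigma))\mid u,v\in P,\ d(u,v)\geq|P|/3\,\}\]
if $P$ is a cycle.
Writing $[t]=\min\{1,\max\{0,t\}\}$, we set
\[\omega_\sigma(P)=[2-e_\sigma(P)/\theta],\qquad\chi(z,P)=[101-d(z,P)/|P|]\quad(z\in B).\]

\medskip

\noindent{\it Step 1: Packing.}
For $z\in B$ and $R\geq1$, we claim that
\begin{equation}\label{eq-pack}
\#\{\,P\mid\omega_\sigma(P)>0,\ R\leq|P|\leq2R,\ d(z,P)=O(R)\,\}=O(1).
\end{equation}
This is clear for vertices.
Each cycle in this set determines two points of $\sigma$, nearest to the vertices $u,v$ realizing $e_\sigma(P)$.
All these points lie in a subpath of length $O(R)$.
If the pairs determined by two cycles are $\theta R$-close, then the cycles coincide by Proposition \ref{prop-metric} (ii).
The claim follows.
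Since $\sigma$ is geodesic, we also have
\begin{equation}\label{eq-mass}
\sum_{z\in\sigma}\chi(z,P)=O(|P|),\qquad\sum_{z\in\sigma}\chi(z,P)\geq|P|/4\quad\text{if }\omega_\sigma(P)>0.
\end{equation}

\noindent{\it Step 2: Definition of $\xi$.}
Put
\[V_\sigma(z,r)=\sum_{|P|>r}\omega_\sigma(P)^2\chi(z,P),\qquad V_\sigma(P)=\min_{z\in P}V_\sigma(z,|P|).\]
The function $\chi(\cdot,P)$ is $|P|^{-1}$-Lipschitz.
Summing over dyadic scales and using \eqref{eq-pack}, we obtain
\begin{equation}\label{eq-osc}
V_\sigma(z,|P|)=V_\sigma(P)+O(1)\quad\text{whenever }\chi(z,P)>0.
\end{equation}
Choose equivariantly a geodesic $\sigma=\sigma(s)$ joining the ends of each side $s$, and let $T\geq1$ be a constant to be fixed in Step 4.
If $L=|s|>0$, put
\[\xi(s)(P)=\omega_\sigma(P)(|P|/L)^{1/2}\quad\text{if }V_\sigma(P)\leq T.\]
In all other cases put $\xi(s)(P)=0$.
For $z\in\sigma$, the sum of $\omega_\sigma(P)^2\chi(z,P)$ over those $P$ with $V_\sigma(P)\leq T$ is at most $T+O(1)$.
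To see this, apply \eqref{eq-osc} to a smallest $P$ contributing to it, and \eqref{eq-pack} to the terms of the same size.
Summing over $z$ and using \eqref{eq-mass}, we get $\|\xi(s)\|^2=O(T)$.
It therefore suffices to bound the inner products from below and then rescale $\xi$.

\medskip

\noindent{\it Step 3: The discrepancy.}
Let $s'$ be parallel to $s$, and write $\sigma'=\sigma(s')$, $\omega=\omega_\sigma$ and $\omega'=\omega_{\sigma'}$.
Let $J$ be the set of $z\in\sigma$ for which some $P_z\in\cal M$ satisfies $\omega(P_z)=\omega'(P_z)=\chi(z,P_z)=1$.
Then $\#J\geq L/2$.
This follows from Lemma \ref{lem-ladder} if $L\geq1000$, and otherwise $s=s'$.
For $z\in J$, put
\[E(z)=\sum_{|P|>|P_z|}(\omega(P)-\omega'(P))^2\chi(z,P).\]
We claim that $\sum_{z\in J}E(z)=O(L)$.

Put $h(w)=d(w,\sigma)+d(w,\sigma')$ for $w\in\sigma\cup\sigma'$.
This function is 1-Lipschitz on each of the two geodesics and is smaller than their lengths.
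Let $\cal P$ be the set of $P$ giving a non-zero term in some $E(z)$.
Since $d(z,\sigma')\leq102|P_z|$, both geodesics pass within $O(|P|)$ of each $P\in\cal P$.
By the definition of $\omega$, there is then $w_P\in\sigma\cup\sigma'$ with
\[d(w_P,P)\leq|P|,\qquad0<|\omega(P)-\omega'(P)|\leq\frac{h(w_P)}{\theta|P|},\qquad h(w_P)=O(|P|).\]
Let $W_P$ be the set of vertices within $h(w_P)/2$ of $w_P$ on the geodesic containing $w_P$.
Then $h(w_P)^2\leq4\sum_{w\in W_P}h(w)$.
If $w\in W_P$, then $d(w,P)=O(|P|)$ and $0<h(w)=O(|P|)$.
For fixed $w$, the sum of $1/|P|$ over all $P$ with $w\in W_P$ is thus $O(1/h(w))$, by \eqref{eq-pack}.
Using \eqref{eq-mass}, we conclude that
\[\sum_{z\in J}E(z)=O\Bigl(\sum_{P\in\cal P}\frac{h(w_P)^2}{|P|}\Bigr)=O\Bigl(\sum_{w\in\sigma\cup\sigma'}h(w)\sum_{P:\,w\in W_P}\frac1{|P|}\Bigr)=O(L).\]

\noindent{\it Step 4: The inner product.}
By Step 3, at least $L/4$ vertices $z\in J$ satisfy $E(z)=O(1)$.
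For such a $z$, let $r$ be the largest integer with
\begin{equation}\label{eq-stop}
\sum_{|P|\geq r}\omega(P)\omega'(P)\chi(z,P)\geq1.
\end{equation}
We have $r\geq|P_z|$, and hence $V_\sigma(z,r)+V_{\sigma'}(z,r)\leq2+E(z)=O(1)$.
By \eqref{eq-osc}, we can fix $T$, depending only on $\theta$, so that every $P$ contributing to \eqref{eq-stop} has $V_\sigma(P)\leq T$ and $V_{\sigma'}(P)\leq T$.
Summing \eqref{eq-stop} over these $z$ and using \eqref{eq-mass}, we get $L/4=O(L\langle\xi(s),\xi(s')\rangle)$.
\end{proof}


\section{Polygons}\label{sec-polygons}

In this section we show that a closed polygon with $n$ mutually unpredictable sides is regular.

\subsection{Hulls of sides}

We first specify which points count as predicted by a side.
For $g\in B$, put $H_0(g)=\{1,g\}$.
Given $H_j=H_j(g)$, let $H_{j+1}$ consist of the following elements:
\begin{enumerate}
\item[(H1)] the elements of $H_jH_j^{-1}$;
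\item[(H2)] for each side $s$ in $H_j$, vertices dividing $\sigma(s)$ into $j+1$ nearly equal parts;
\item[(H3)] for each cycle $C$ having two vertices at distance at least $|C|/15$ which are both within $2\theta|C|$ of $H_j$, vertices dividing $C$ into $j+1$ nearly equal parts;
\item[(H4)] every $\lambda\in B$ with $d(\lambda s,s')<|s|/(8n)$ for some sides $s,s'$ in $H_j$.
\end{enumerate}
Here nearly equal lengths differ by at most one.
A pair of points of $H_j$ gives rise to boundedly many cycles in (H3), by Proposition \ref{prop-metric} (ii), because their lengths are comparable to the distance between the two points.
A pair of sides gives rise to at most one $\lambda$ in (H4), by Proposition \ref{prop-metric} (iv).
So there are constants $K_j$, independent of $g$, such that $H_j(g)$ has at most $K_j$ elements, all of length at most $K_j|g|$.
The sets $H_j(g)$ increase with $j$.

For a side $s=(x,y)$, put $H_j(s)=xH_j(x^{-1}y)$.
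We say that $s$ and $s'$ are {\it $j$-linked} if a side in one of $H_j(s)$ and $H_j(s')$ is parallel to a side in the other.

\begin{thm}\label{thm-polygon}
For each $\eta>0$ there is $j$ with the following property.
Let $s_i=(x_i,y_i)$, $1\leq i\leq r$, be sides with $L=\max_i|s_i|\geq j$ and $d(y_i,x_{i+1})\leq L/j$ for $i<r$.
\begin{enumerate}
\item[(i)] Let $r=n$ and $d(y_n,x_1)\leq L/j$, and read indices modulo $n$.
Assume either that no two of the sides are $j$-linked, or that all have length at least $\eta L$ and no two consecutive ones are $j$-linked.
Then some $u\in B$ satisfies $d(us_i,s_{i+1})\leq\eta L$ for all $i$.
\item[(ii)] Let $r\leq3$.
Assume that all sides have length at least $\eta L$, and that $s_i$ and $s_{i+1}$ are not $j$-linked for $i<r$.
Then for each $i$ we have $d(x_1,y_i)\geq|s_1|+\cdots+|s_i|-\eta L$, and every geodesic with ends within $L/j$ of $x_1$ and $y_r$ passes within $\eta L$ of $y_i$.
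\end{enumerate}
\end{thm}

\subsection{Convex subsets of an asymptotic cone}

Fix numbers $L_k\to\infty$ and a non-principal ultrafilter, and consider the ultralimit of the Cayley graph with base point $1$ and metrics $d/L_k$.
For the rest of this section, statements about $k$ are understood along the ultrafilter.
The group $G$ of sequences $(g_k)$ with $|g_k|=O(L_k)$ acts on this cone by isometries.
A {\it segment} is a limit of geodesics of length $O(L_k)$, and a {\it circle} is a limit of cycles of length comparable to $L_k$.
Lengths and measures on a circle refer to the limit of the rescaled arc-length.
Each circle $C$ is rotated through $|C|/n$ by an element of $G$.
We use the terms ``taut'' and ``runs along'' in the cone as before.

\begin{defn}
A closed subset $U$ of the cone is {\it convex} if
\begin{enumerate}
\item[(C1)] the pairs joined by a segment contained in $U$ are dense in $U\times U$; and
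\item[(C2)] $U$ contains every circle that runs along a segment contained in $U$.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem-convex}
The following assertions hold for a convex set $U$.
\begin{enumerate}
\item[(i)] A taut path $q$ whose ends are at distance less than $|q|/300$ from $U$ has an inner point in $U$.
\item[(ii)] A taut path with both ends in $U$ is contained in $U$.
\item[(iii)] If an arc of a circle $C$ lies within $\theta|C|$ of $U$, then it is contained in $U$ apart from two end portions of length at most $400\theta|C|$.
\end{enumerate}
\end{lem}

\begin{proof}
In (i), choose a segment $\tau\subset U$ whose ends are within $|q|/250$ of those of $q$.
Apply Lemma \ref{lem-ladder} to paths approximating $q$ and $\tau$, at the midpoint of the former.
If the first alternative holds, or if the cycles have length $o(L_k)$, then the midpoint of $q$ lies in $\tau$.
Otherwise a circle $C$ runs along $q$ and $\tau$.
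Then $C\subset U$, and a subpath of $q$ of length at least $0.4|C|$ lies within $\theta|C|$ of $U$.
Its middle portion of length $|C|/10$ consists of inner points of $q$, has length at most $|q|/4$, and satisfies the hypothesis of (i).
Repeating the argument, we either reach a point of $U$ or get nested subpaths shrinking to a point of $U$.

For (ii), apply (i) to the closure of a component of $q\setminus U$.
In (iii), every subarc of length $400\theta|C|$ meets $U$ by (i), and (ii) fills the gaps.
\end{proof}

\begin{lem}\label{lem-triangle}
Let three non-degenerate segments $q_1,q_2,q_3$ form a simple closed curve $S$.
Suppose that $q_1$ and $q_2$ are intersections of $S$ with convex sets.
Then there is a circle $C$ with non-overlapping arcs $I_1,I_2,I_3$, some possibly absent, such that
\[\textstyle\sum_i|I_i|\geq(1-\e)|C|,\qquad|I_i|\leq(1/2+\e)|C|,\]
and $I_i$ is at Hausdorff distance at most $\theta|C|$ from a subpath of $q_i$.
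Moreover, $C$ lies in no convex set whose intersection with $S$ is one of the $q_i$.
\end{lem}

\begin{proof}
We cut the corners so that Proposition \ref{prop-metric} (iii) cannot produce a cycle of length $o(L_k)$.
By Lemma \ref{lem-convex} (i), the two segments at a corner $p$ can be named $q$ and $q'$ so that $d(w,q')\geq d(w,p)/300$ for all $w\in q$.
Pass to approximating geodesics, denoted by the same letters, and put $h=d(\cdot,q')$.
Let $w$ be a vertex of $q$ minimizing $h(w)-d(w,p)/600$, where $p$ now denotes the relevant end of $q$.
Then $d(w,p)=o(L_k)$.
Join $w$ to $q'$ by a shortest path $s$, also of length $o(L_k)$.
Consider the path which follows $q$ from its far end to $w$, then $s$, and then $q'$ to its far end.
Until it reaches $q'$, the function $h$ decreases with average slope at least $1/600$ between any point of $q$ and any point of $s$.
It follows that each subpath has length at most $1201$ times the distance between its ends.

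Doing this at all three corners, we get a closed path $q'_1s_1q'_2s_2q'_3s_3$ in which $q'_i$ is a geodesic converging to $q_i$ and $|s_i|=o(L_k)$.
A middle edge of $q'_1$ is traversed only once, so Proposition \ref{prop-metric} (iii) gives a cycle $C_k$, and $|C_k|=O(L_k)$.

Suppose $|C_k|=o(L_k)$.
The three segments have no common point, so at most two arcs are present, and the corresponding subpaths from (iii)(a) lie in a single path $q'_is_iq'_{i+1}$.
If one arc is present, its subpath has length at least $0.9|C_k|$ and ends at distance at most $3\e|C_k|$.
If two are present, one of the two non-overlapping subpaths has length at least $0.48|C_k|$, and each of its ends is within $3\e|C_k|$ of an end of the other.
In both cases $q'_is_iq'_{i+1}$ has a subpath of length at least $0.48|C_k|$ with ends at distance at most $3\e|C_k|$.
This contradicts the previous estimate.

The cycles $C_k$ therefore converge to a circle $C$, and (iii)(b) gives the required arcs.
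Finally, let $U\supset C$ be convex with $U\cap S=q_i$.
Some $I_l$ with $l\neq i$ has length at least $0.24|C|$.
By Lemma \ref{lem-convex} (i), $U$ contains an inner point of $q_l$, a contradiction.
\end{proof}

\subsection{Chains of pieces}

Let $(s^k)$ be a sequence of sides within $O(L_k)$ of the base point, with length comparable to $L_k$.
Its {\it piece} is the closure of the union over $j$ of the ultralimits of the finite sets $H_j(s^k)$.
Short chains of pieces will turn out to behave like the pieces of a tree-graded space \cite{drutu-sapir}.

\begin{lem}\label{lem-piece}
Every piece $Z$ is convex.
If a circle $C$ is not contained in $Z$, then $C\cap Z$ is empty, a point, or an arc of length at most $|C|/n$.
\end{lem}

\begin{proof}
We may assume $s^k=(1,g_k)$.
Condition (C1) follows from (H2).
By (H3), $Z$ contains every circle $C$ having two points at distance at least $|C|/10$ which are within $\theta|C|$ of $Z$.
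This proves (C2).
It also shows that if $C\not\subset Z$, then $C\cap Z$ has diameter at most $|C|/10$, and so is connected by Lemma \ref{lem-convex} (ii).

By (H1), the sequences that lie in $H_j(g_k)$ for some fixed $j$ form a subgroup $H$ of $G$, and $Z$ is the closure of the $H$-orbit of the base point.
If the arc $C\cap Z$ were longer than $|C|/n$, then the rotation $u\in G$ of $C$ would send two distinct points of $Z$ into $Z$.
By (H4) we would have $u\in H$.
Then $uZ=Z$, which forces $C\subset Z$.
\end{proof}

A {\it chain} of length $r$ consists of pieces $Z_1,\ldots,Z_r$ and points $p_0,\ldots,p_r$ such that $p_{i-1}$ and $p_i$ are distinct points of $Z_i$, and $Z_i\cap Z_{i+1}=\{p_i\}$ for $i<r$.
It is {\it closed} if $p_r=p_0$ and $Z_r\cap Z_1=\{p_0\}$.

\begin{lem}\label{lem-chain}
For a chain of length $2\leq r\leq0.4n$, put $U'=Z_1\cup\cdots\cup Z_{r-1}$.
Then $U'\cap Z_r=\{p_{r-1}\}$, every segment from $U'$ to $Z_r$ passes through $p_{r-1}$, and $U=U'\cup Z_r$ is convex.
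\end{lem}

\begin{proof}
Write $p=p_{r-1}$.
By induction, $U'$ is convex and coincides with $Z_{r-1}$ near $p$.
If $U'\cap Z_r$ had a second point, then a segment from $p$ to it would lie in both sets, and its initial portion would lie in $Z_{r-1}\cap Z_r$.
Thus $U'\cap Z_r=\{p\}$.
Note also that by Lemma \ref{lem-piece},
\begin{equation}\label{eq-count}
\text{a circle $C$ meeting $U$ in measure more than $0.4|C|$ lies in some $Z_i$.}
\end{equation}

Suppose that a segment $q$ from $x\in U'$ to $y\in Z_r$ avoids $p$.
Shortening it, we may assume that it meets $U'$ only in $x$ and $Z_r$ only in $y$.
Lemma \ref{lem-triangle} applies to segments $[x,p]\subset U'$, $[p,y]\subset Z_r$ and $q$.
It gives a circle $C$ contained in neither $U'$ nor $Z_r$.
By Lemma \ref{lem-convex} (iii), $C\cap U$ has measure at least $0.49|C|$, contrary to \eqref{eq-count}.
So every such segment passes through $p$, and $U$ satisfies (C1).

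Let a circle $C$ run along a segment $\tau\subset U$.
We may assume that $p$ divides $\tau$ into $\tau'\subset U'$ and $\tau''\subset Z_r$.
The points of $C$ within $0.01|C|$ of $p$ lie in an arc of length at most $0.021|C|$.
Remove it from the arc of $C$ which is close to $\tau$.
At most two arcs remain, and no point of them is within $\theta|C|$ of both $\tau'$ and $\tau''$.
By connectedness, each of them lies within $\theta|C|$ of $U'$ or within $\theta|C|$ of $Z_r$.
By Lemma \ref{lem-convex} (iii), $C\cap U$ has measure at least $0.42|C|$, and \eqref{eq-count} gives (C2).
\end{proof}

\begin{prop}\label{prop-closed}
If a closed chain has length $r\leq n$, then $r=n$, and some $u\in G$ satisfies $up_{i-1}=p_i$ for all $i$.
\end{prop}

\begin{proof}
By Lemma \ref{lem-chain}, a chain of length at most $0.4n$ has distinct end points, and near each of them its union coincides with the terminal piece.
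Hence $r>0.4n$.
Divide the closed chain into three chains of length at most $0.4n$, with convex unions $U_1,U_2,U_3$.
As at the beginning of the last proof, any two of these meet only at their common end point.
Apply Lemma \ref{lem-triangle} to segments joining these three points.
We get a circle $C$ which lies in no $Z_i$.
By Lemma \ref{lem-convex} (iii), it meets $\bigcup Z_i$ in measure at least $0.99|C|$.
The sets $J_i=C\cap Z_i$ are connected and have length at most $|C|/n$, so at most $0.01n$ of them are empty.

Let $J_i$ and $J_l$ be non-empty, with only empty ones between them in the cyclic order.
The set $W=Z_i\cup\cdots\cup Z_l$ is convex, and $C\cap W=J_i\cup J_l$.
Take $x\in J_i$ and $y\in J_l$.
A segment from $x$ to $y$ lies in $W$.
By Proposition \ref{prop-metric} (i), an arc of $C$ from $x$ to $y$ lies within $\theta|C|$ of $W$.
Since $C\cap W$ has measure at most $2|C|/n$, Lemma \ref{lem-convex} (iii) shows that this arc is taut, and so it is contained in $W$.
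Therefore $J_i$ meets $J_l$.
By Lemma \ref{lem-chain}, $l=i+1$ and the common point is $p_i$.

Thus all $p_i$ lie on $C$, and $p_{i-1}$ is joined to $p_i$ by an arc in $J_i$ of positive length at most $|C|/n$.
Consecutive arcs have only one point in common, so they all point in the same direction.
They must cover $C$, and there are at most $n$ of them.
Hence there are exactly $n$, each of length $|C|/n$, and the rotation of $C$ is the desired element $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-polygon}]
Suppose that there is a counterexample for every $j=k$.
Translate it so that $x_1=1$, and form the cone with $L_k$ the corresponding value of $L$.
Discard the sides of length $o(L_k)$.
If two sequences of sides are not $k$-linked, then their pieces have at most one common point, since approximations of two common points would form parallel sides.
The pieces of the remaining sides therefore form a chain.
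In (i) this chain is closed.
Proposition \ref{prop-closed} shows that no side was discarded and provides $u$.
In (ii), Lemma \ref{lem-chain} shows that every segment from $p_0$ to $p_r$ passes through $p_1,\ldots,p_{r-1}$ in this order.
Either conclusion contradicts the choice of the counterexamples.
\end{proof}


\section{Proper cocycles}\label{sec-proper}

In this section and the next, $\Gamma$, $(X,\mu)$ and $c$ are as in Theorem \ref{thm-cocycle}.

\subsection{Spectral estimates}

Probability measures on groups are assumed to have finite support.
For such a measure $\nu$, let $\|\nu\|$ be the norm of its convolution operator on the regular representation.
This norm does not change on passing to a larger group, and does not decrease on passing to a quotient \cite[Lemma 2.1]{oo}.
By Kesten's theorem, a non-amenable group carries measures of arbitrarily small norm.

Let $\Gamma$ act on $L^2(X,\ell^2(\cal M))$ by $(\pi(g)F)(x)=c(x,g)F(xg)$.
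As $c$ is proper and $\cal M$ has finite stabilizers, $\pi$ is contained in a multiple of the regular representation.
Hence
\begin{equation}\label{eq-gap}
\sum_g\nu(g)\langle F,\pi(g)F'\rangle\leq\|\nu\|\,\|F\|\,\|F'\|
\end{equation}
for non-negative $F$ and $F'$.
For each $\lambda\in B$, the function $g\mapsto\mu\{x\mid c(x,g)=\lambda\}$ is a coefficient of $\pi$ between unit vectors.
In particular, $|c(\cdot,g)|\to\infty$ in measure as $g$ leaves every finite subset of $\Gamma$.

From now on $x$ is a random point with law $\mu$.
All random elements of $\Gamma$ are jointly independent of $x$.
If $t$ is one of them, then $xt$ has law $\mu$ and is again independent of all of them.
We will often use this to move the base point from $x$ to $xt$.
For $t,a\in\Gamma$, define the side
\[s(t,a)=(c(x,t),c(x,ta)).\]

\begin{lem}\label{lem-link}
Let $a,a'\in\Gamma$ be fixed, and let $t$ and $g$ be random elements, $g$ having law $\nu$.
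Then $s(t,a)$ and $s(tg,a')$ are $j$-linked with probability at most $K_j^4\|\nu\|/\kappa$.
\end{lem}

\begin{proof}
We may assume $t=1$.
List the sides in $H_j(c(x,a))$ as $P_i(x)$ and those in $H_j(c(x,a'))$ as $Q_l(x)$, where $1\leq i,l\leq K_j^2$ and repetitions are allowed.
If the two sides are $j$-linked, then $\langle\xi(P_i(x)),c(x,g)\xi(Q_l(xg))\rangle\geq\kappa$ for some $i$ and $l$.
Each of these non-negative random variables has expectation at most $\|\nu\|$, by \eqref{eq-gap}.
\end{proof}

Since $B(2,n)$ contains $B(\infty,n)$, we can fix a copy of $B(4,n)$ in $\Gamma$.
Let $N$ be the kernel of the retraction $B(4,n)\to B(2,n)$ killing two generators.
It contains a copy of $B(2,n)$, and is thus non-amenable.

\begin{lem}\label{lem-powers}
For each $\delta>0$ there is a random element $v$ of $\Gamma$ such that the law of $(avg)^i$ has norm at most $\delta$ for all $a,g\in N$ and $0<i<n$.
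\end{lem}

\begin{proof}
The group $B(2,n)$ is $C^*$-simple \cite[Theorem 1.2]{oo}.
By the theorem of Haagerup and Kennedy (\cite{haagerup}, \cite[Theorem 6.3]{kennedy}), every element of trace zero in its reduced $C^*$-algebra therefore has averages of conjugates by group elements with arbitrarily small norm.
Apply this to $y+y^2+\cdots+y^{n-1}$, where $y$ is a free generator.
As all coefficients are non-negative, we get a random conjugate $\bar v$ of $y$ such that the law of $\bar v^i$ has norm at most $\delta$ for $0<i<n$.
Let $v$ be a lift of $\bar v$ to $B(4,n)$.
The image of $(avg)^i$ in $B(2,n)$ is $\bar v^i$, and the lemma follows.
\end{proof}

\subsection{Congruence of long sides}

We now consider sequences of random objects indexed by $k$, and usually omit the index.
The symbol $o(\cdot)$ refers to convergence in probability as $k\to\infty$, and ``w.h.p.''\ means ``with probability tending to one''.
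The next proposition is the only place in the proof of Theorem \ref{thm-cocycle} where the law in $\Gamma$ is applied to the cocycle.

\begin{prop}\label{prop-cong}
Let $a=a_k$ and $g=g_k$ be random elements of $\Gamma$.
Suppose that there are numbers $R_k\to\infty$ such that $|c(x,g)|\leq R_k$ w.h.p.\ and $R_k=o(|c(x,a)|)$.
Assume one of the following conditions:
\begin{enumerate}
\item[(I)] $a$ and $g$ take values in $N$.
\item[(II)] For some numbers $T_k$, the sequence $\log(|c(x,a)|/T_k)$ is bounded in probability.
\end{enumerate}
Then $\min_{\lambda\in B}d(\lambda s(1,a),s(g,a))=o(|c(x,a)|)$.
\end{prop}

\begin{proof}
Fix $\delta\in(0,1)$ and take $0<\eta<\delta/(8n)$.
In case (II), take $\eta$ so small that, for large $k$, any $n$ random variables with the law of $|c(x,a)|$ have all their ratios at least $\eta$ with probability at least $1-\delta$.
Let $j$ be given by Theorem \ref{thm-polygon}, and put $\delta'=\kappa\delta/(n^2K_j^4)$.
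Let $v$ be independent of $(a,g)$, with a law not depending on $k$.
In case (I) we take this law from Lemma \ref{lem-powers} for $\delta'$, and in case (II) we take any law of norm at most $\delta'$.

Let $w$ be $av$ or $avg$.
Since $w^n=1$, the sides $s_i=s(w^i,a)$ are indexed by $\mathbb Z/n\mathbb Z$.
The length of each has the law of $|c(x,a)|$, and w.h.p.\ the end of each is within $2R_k$ of the beginning of the next.
Condition on $(a,g)$ and apply Lemma \ref{lem-link} to all pairs of these sides in case (I), and to consecutive pairs in case (II).
We see that the hypotheses of Theorem \ref{thm-polygon} (i) hold with probability at least $1-2\delta-o(1)$.
When they hold, $|s_0|$ is at least half of the maximal length, and so $s_1$ is within $2\eta|s_0|$ of a translate of $s_0=s(1,a)$.

Using both choices of $w$, we conclude that with probability at least $1-4\delta-o(1)$, the side $s(avg,a)$ is within $8\eta|s(av,a)|$ of a translate of $s(av,a)$.
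Now move the base point to $xav$ and let $\delta\to0$.
\end{proof}


\section{Cocycle superrigidity}\label{sec-super}

We will run the argument of this section twice, first for $N$ and then for $\Gamma$.
Let a group $\Delta$ and a sequence $b=b_k$ in $\Delta$ satisfy one of the following conditions:
\begin{enumerate}
\item[(I)] $\Delta=N$, and $b_k$ leaves every finite set.
\item[(II)] $\Delta=\Gamma$, and $\log(|c(x,b_k)|/T_k)$ is bounded in probability for some $T_k\to\infty$.
\end{enumerate}

\subsection{Approximate homomorphisms}

Choose measures $\nu_k$ on $\Delta$ with $\|\nu_k\|\to0$, and numbers $R_k\to\infty$ such that $|c(x,h)|=o(R_k)$ when $h$ has law $\nu_k$.
A random element is {\it small} if it is a product of a bounded number of factors, each of which is a fixed element of $\Delta$ or has law $\nu_k$.
Replacing $(b_k)$ by a subsequence, we may assume that $L=|c(x,b)|$ satisfies $R_k=o(L)$.

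Write $[t]=s(t,b)$.
For $t\in\Delta$, let $f(x,t)=f_k(x,t)$ be the element $\lambda\in B$ with
\[d(\lambda[1],[t])<L/(8n)\]
if there is one, and put $f(x,t)=1$ otherwise.
Such a $\lambda$ is unique by Proposition \ref{prop-metric} (iv).

\begin{lem}\label{lem-approx}
For fixed $g,h\in\Delta$, we have w.h.p.
\begin{align}
f(x,gh)&=f(x,g)f(x,h),\label{eq-hom}\\
f(xh,g)&=c(x,h)^{-1}f(x,hgh^{-1})c(x,h).\label{eq-equiv}
\end{align}
Moreover, for each $\delta>0$ there is a finite set $F\subset\Delta$ such that, for all large $k$, the set $f(x,F)$ has more than $n$ elements with probability at least $1-\delta$.
\end{lem}

\begin{proof}
Call two tuples of sides {\it congruent}, written $\cong$, if a single element of $B$ moves each side of the first to within $o(L)$ of the corresponding side of the second.
For random $t,a\in\Delta$, Proposition \ref{prop-cong} gives
\begin{equation}\label{eq-move}
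s(t,a)\cong s(tg,a)\quad\text{if $g$ is small and $|s(t,a)|/L$ tends to a positive constant.}
\end{equation}
Let $v$ have law $\nu_k$, and put $z=bvb^{-1}$.
If $[t]\cong[1]$, then \eqref{eq-move} gives $[tg]\cong[t]$ for small $g$.
It also gives $[tz]\cong[t]$, because the reverses of these two sides are $s(tbv,b^{-1})$ and $s(tb,b^{-1})$.
Hence $[t]\cong[1]$ whenever $t$ is a bounded product of small elements and copies of $z$.
By uniqueness, this congruence is w.h.p.\ realized by $f(x,t)$.

Let $g\in\Delta$ be fixed, and let $h$ be a small element whose law has norm tending to zero.
We claim that
\begin{equation}\label{eq-pair}
([1],[h])\cong([z],[zh])\cong([gz],[gzh])\cong([g],[gh]).
\end{equation}
For $t$ as above, consider the two sequences of sides
\begin{align*}
\cal A(t)&:\quad s(tb,b^{-1}),\ s(th,b);\\
\cal A'(t)&:\quad s(t,b),\ s(tzb,b^{-1}),\ s(tzh,b).
\end{align*}
Their sides have length $(1+o(1))L$.
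Since $zb=bv$, each side ends within $o(L)$ of the beginning of the next.
The laws of $b^{-1}h$ and $bv$ have norm tending to zero.
By Lemma \ref{lem-link}, for each fixed $j$, consecutive sides are w.h.p.\ not $j$-linked.
Theorem \ref{thm-polygon} (ii) thus applies.
It shows that the sides spanned by the two extreme points of $\cal A(t)$ and of $\cal A'(t)$, namely $s(tb,b^{-1}hb)$ and $s(t,zhb)$, have lengths $(2+o(1))L$ and $(3+o(1))L$.
It also shows that two sequences of the same kind are congruent as soon as their spanning sides are.
Indeed, after a translation their intermediate points lie within $o(L)$ of one geodesic, at the same distances from its initial point up to $o(L)$.

Now \eqref{eq-move} with $a=b^{-1}hb$ and the small element $v$ gives $\cal A(t)\cong\cal A(tz)$.
For $t=1$ and $t=g$, these are the first and third congruences in \eqref{eq-pair}.
With $a=zhb$ and the small element $g$, it gives $\cal A'(1)\cong\cal A'(g)$, which contains the second.

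By \eqref{eq-pair} and uniqueness, \eqref{eq-hom} holds w.h.p.\ for such a random $h$.
Let $h_0\in\Delta$ be fixed and let $h$ have law $\nu_k$.
Using both $h$ and $h_0h$, and omitting $x$, we get w.h.p.
\[f(gh_0)f(h)=f(gh_0h)=f(g)f(h_0h)=f(g)f(h_0)f(h).\]
This proves \eqref{eq-hom} for fixed elements.
Both $c(x,h)f(xh,g)c(x,h)^{-1}$ and $f(x,hg)f(x,h)^{-1}$ move $[h]$ to within $o(L)$ of $[hg]$.
They are therefore equal w.h.p., and \eqref{eq-equiv} follows.

Finally, let $g_0,\ldots,g_n$ be independent with a fixed law $\nu$ on $\Delta$.
Outside an event of probability $o(1)$, the equality $f(x,g_i)=f(x,g_l)$ implies that $[g_i]$ and $[g_l]$ are $0$-linked.
If $\|\nu\|$ is small enough, Lemma \ref{lem-link} shows that the support of $\nu$ can be taken as $F$.
\end{proof}

\subsection{Passage to the limit}

In the next proof we compare the cocycle at two conditionally independent points, a device also used in Popa's untwisting argument \cite{popa}.

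\begin{lem}\label{lem-tight}
For each $h\in\Delta$, the sequence $|f_k(x,h)|$ is bounded in probability.
\end{lem}

\begin{proof}
Put $e(x,h)=f(x,h)^{-1}c(x,h)$.
Let finite sets $F_k$ increase to $\Delta$ so slowly that, for each fixed $h$, we have w.h.p.
\[f(xh,g)=e(x,h)^{-1}f(x,g)e(x,h)\quad\text{for all }g\in F_k.\]
This is possible by Lemma \ref{lem-approx}, which also shows that $f(x,F_k)$ has trivial centralizer w.h.p.
Choose a representative in each conjugacy class of $F_k$-tuples in $B$, and write $f(x,\cdot)|_{F_k}=\psi(x)\tau_x\psi(x)^{-1}$, where $\tau_x$ is a representative.
For fixed $h$, we then have w.h.p.
\begin{equation}\label{eq-untwist}
\tau_{xh}=\tau_x,\quad e(x,h)=\psi(x)\psi(xh)^{-1},\quad c(x,h)=\psi(x)\tau_x(h)\psi(xh)^{-1}.
\end{equation}

Let $\mu_k$ be the probability measure on $X\times X$ with density
\[D(x,x')=\sum_P\mu(P)^{-1}1_P(x)1_P(x'),\]
where $P$ runs through the non-null level sets of $x\mapsto\tau_x$.
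Both of its marginals are $\mu$.
Translating one variable by $h$ changes $D$ in $L^1$ by at most $\sum_P\mu(P\triangle Ph)$, which tends to zero by \eqref{eq-untwist}.
Put $E(x,x')=\psi(x)\psi(x')^{-1}$.
With respect to $\mu_k$, we have w.h.p.
\begin{equation}\label{eq-two}
c(x,h)E(xh,x'h)=E(x,x')c(x',h).
\end{equation}

We claim that $|E|$ is bounded in probability with respect to $\mu_k$.
Otherwise, along a subsequence, $\mu_k\{|E|>r_k\}\geq\delta$ for some $\delta>0$ and $r_k\to\infty$.
Regard $c$ as a proper cocycle over the diagonal action on $X\times X$, depending on the first coordinate, and let $\pi$ be the corresponding representation.
The vector
\[\Xi(x,x')=D(x,x')^{1/2}\,\xi(1,E(x,x'))\]
has norm at most one.
By \eqref{eq-two}, the translate of $(1,E(xh,x'h))$ by $c(x,h)$ is parallel to $(1,E(x,x'))$ on a set of $\mu_k$-measure at least $\delta-o(1)$.
Since $D$ is asymptotically invariant, $\langle\Xi,\pi(h)\Xi\rangle\geq\kappa\delta-o(1)$ for every $h\in\Delta$.
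By \eqref{eq-gap}, every measure on $\Delta$ has norm at least $\kappa\delta$.
This contradicts non-amenability, and the claim follows.

The law of $(xh,x')$ under $\mu_k$ is asymptotic to $\mu_k$ in total variation, and $e(x,h)=E(x,x')E(xh,x')^{-1}$ w.h.p.
Hence $|e(x,h)|$ is bounded in probability, and so is $|f(x,h)|$.
\end{proof}

\begin{lem}\label{lem-unique}
If two homomorphisms $\rho,\rho'$ from a group into $B$ have infinite image and agree on a finite index subgroup, then they are equal.
\end{lem}

\begin{proof}
We may assume that the subgroup is normal.
Its image is infinite and is centralized by $\rho(g)^{-1}\rho'(g)$ for every $g$.
Now use (O6).
\end{proof}

\begin{prop}\label{prop-untwist}
The conclusion of Theorem \ref{thm-cocycle} holds for the restriction of $c$ to $\Delta$.
\end{prop}

\begin{proof}
Let $\cal H$ be the standard Borel space of homomorphisms $\Delta\to B$ with infinite image.
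The group $B$ acts freely on $\cal H$ by conjugation.
This action has a Borel transversal: in a fixed exhaustion of $\Delta$, take the first finite set on which $\rho$ has more than $n$ values, and require the restriction of $\rho$ to it to be a chosen representative of its conjugacy class.
Write $\rho=\varphi(\rho)\bar\rho\,\varphi(\rho)^{-1}$ with $\bar\rho$ in the transversal.
Let $\Delta$ act on $X\times\cal H$ by
\[(x,\rho)h=(xh,\rho^{x,h}),\qquad\rho^{x,h}(g)=c(x,h)^{-1}\rho(hgh^{-1})c(x,h).\]
Since $\rho^{x,h}$ is the conjugate of $\rho$ by $c(x,h)^{-1}\rho(h)$, the function $\bar\rho$ is invariant, and
\begin{equation}\label{eq-exact}
c(x,h)=\varphi(\rho)\bar\rho(h)\varphi(\rho^{x,h})^{-1}.
\end{equation}

Pass to a subsequence along which, for all finite $F\subset\Delta$ and $t\in B^F$, the indicator function of $\{x\mid f_k(x,\cdot)|_F=t\}$ converges weak$^*$ in $L^\infty(X)$.
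By Lemma \ref{lem-tight}, the limits are the marginals of a measurable family of probability measures $\beta_x$ on $B^\Delta$.
By Lemma \ref{lem-approx}, almost every $\beta_x$ is carried by $\cal H$, and $\int\delta_x\otimes\beta_x\,d\mu(x)$ is $\Delta$-invariant.

Choose $(x,\rho,\rho')$ according to the invariant measure $\int\delta_x\otimes\beta_x\otimes\beta_x\,d\mu(x)$.
By \eqref{eq-exact}, the action of $h$ changes $\lambda=\varphi(\rho)^{-1}\varphi(\rho')$ into $\bar\rho(h)^{-1}\lambda\bar\rho'(h)$.
Given $(\bar\rho,\bar\rho')$, the law of $\lambda$ is thus an invariant probability measure for this action of $\Delta$ on the countable set $B$.
Almost surely, the stabilizer of $\lambda$ has finite index.
This stabilizer is $\{h\mid\rho(h)=\rho'(h)\}$, so $\rho=\rho'$ by Lemma \ref{lem-unique}.
Hence $\beta_x$ is a Dirac measure for a.e.\ $x$, and \eqref{eq-exact} is the desired formula.
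\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-cocycle}]
Proposition \ref{prop-untwist} in case (I) gives $c(x,h)=\varphi(x)\rho_x(h)\varphi(xh)^{-1}$ for $h\in N$, with $\rho_x\in{\rm Hom}(N,B)$.
Take a measure $\nu$ on $N$ with $\|\nu\|<1/(2m+1)$, and let $S$ be its support.
The ball of radius $k$ in $B$ has at most $(2m+1)^k$ elements.
If $b$ has law $\nu^{*k}$, then by \eqref{eq-gap} the probability that $|c(x,b)|\leq k$ is at most $((2m+1)\|\nu\|)^k$.
We can therefore choose $b_k\in S^k$ such that $|c(x,b_k)|>k$ w.h.p.
On the other hand,
\[|c(x,b_k)|\leq|\varphi(x)|+k\max_{s\in S}|\rho_x(s)|+|\varphi(xb_k)|.\]
So $(b_k)$ satisfies condition (II) with $T_k=k$.
Proposition \ref{prop-untwist} in case (II) completes the proof.
\end{proof}


\section{Coupling rigidity}\label{sec-coup}

In a coupling of $\Lambda$ and $\Gamma$, we let $\Lambda$ act on the left and $\Gamma$ on the right.
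The following definition is that of \cite{kida-ama} and \cite{kida-exa}, specialized to a countable ambient group.

\begin{defn}\label{defn-coup}
A subgroup $\Gamma$ of a countable group $G$ is {\it coupling rigid} with respect to $G$ if the following two conditions hold:
\begin{itemize}
\item Each coupling $\Sigma$ of $\Gamma$ with itself has a measurable map $\Phi\colon\Sigma\to G$ with $\Phi(g\sigma h)=g\Phi(\sigma)h$ for all $g,h\in\Gamma$ and a.e.\ $\sigma$.
\item No non-trivial element of $G$ has a finite orbit under conjugation by $\Gamma$.
\end{itemize}
\end{defn}

Let $\comm(\Gamma)$ be the group of isomorphisms between finite index subgroups of $\Gamma$, two being identified if they agree on a finite index subgroup.
If $\Gamma$ is an infinite finitely generated subgroup of $B$, then $\comm(\Gamma)$ is countable, and $\Gamma$ embeds in it by inner automorphisms, by (O6).
Such a $\Gamma$ contains $B(2,n)$ \cite{ivanov}, so Theorem \ref{thm-cocycle} applies to it.

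\begin{lem}\label{lem-extend}
Every isomorphism between finite index subgroups of $B(m,n)$ and $B(m',n)$, $m'\geq2$, extends uniquely to an isomorphism of these groups.
\end{lem}

\begin{proof}
Let $\alpha$ be such an isomorphism, with domain $\Gamma_0$.
Choose representatives $t_x$ of the cosets $x\in X=\Gamma_0\backslash B$, with $1$ representing $\Gamma_0$.
The cocycle $c(x,g)=\alpha(t_xgt_{xg}^{-1})$ is proper.
Evaluating the formula of Theorem \ref{thm-cocycle} at the trivial coset, we see that $\alpha$ extends to a homomorphism.
So does $\alpha^{-1}$, and Lemma \ref{lem-unique} gives the rest.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-me}]
(i) Let $\Sigma$ be a coupling of $\Gamma$ with itself, and let $X$ be a fundamental domain for the left action, normalized to have measure one.
Then $\Sigma$ is identified with $\Gamma\times X$, and the right action takes the form $(\lambda,x)g=(\lambda c(x,g),xg)$.
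The cocycle $c$ has values in $\Gamma$ and is proper as a cocycle into $B$.
Let $\varphi$ and $\rho_x$ be given by Theorem \ref{thm-cocycle}, and put $\alpha_x=\varphi(x)\rho_x\varphi(x)^{-1}$.
Then
\begin{equation}\label{eq-alpha}
\alpha_x(ghg^{-1})=c(x,g)\alpha_{xg}(h)c(x,g)^{-1}\quad(g,h\in\Gamma).
\end{equation}

We claim that $\alpha_x$ restricts to an isomorphism between finite index subgroups of $\Gamma$.
By ergodic decomposition we may assume that $X$ is ergodic, so that $\rho_x=\rho$ is constant.
The map $\Psi(\lambda,x)=\lambda\varphi(x)$ satisfies $\Psi(g\sigma h)=g\Psi(\sigma)\rho(h)$.
It takes its values in a single double coset $\Gamma\lambda_0\rho(\Gamma)$, and its fibers over this set all have the same positive measure.
That measure is finite, because the left translates of a fiber are disjoint.
The kernel of $\rho$ preserves each fiber, so it is finite, and hence trivial by (O6).
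Both actions on $\Sigma$ have fundamental domains of finite measure.
The double coset therefore consists of finitely many cosets of $\Gamma$, and of finitely many cosets of $\rho(\Gamma)$.
This says that $\Gamma\cap\alpha_x(\Gamma)$ has finite index in both $\alpha_x(\Gamma)$ and $\Gamma$, as claimed.

By \eqref{eq-alpha}, the map $\Phi(\lambda,x)=\lambda\alpha_x\in\comm(\Gamma)$ is equivariant.
If $\alpha\in\comm(\Gamma)$ commutes with a finite index subgroup of $\Gamma$, then $\alpha(g)=\alpha g\alpha^{-1}=g$ on a finite index subgroup, and so $\alpha$ is trivial.
Thus $\Gamma$ is coupling rigid with respect to $\comm(\Gamma)$.
By Lemma \ref{lem-extend}, $\comm(B)=\aut(B)$.

(ii) We use Furman's theorem \cite{furman-mer} in the form of \cite[Theorem 3.5]{kida-ama}.
It states that if $\Gamma$ is coupling rigid with respect to $G$ and $\Sigma$ is a coupling of a countable group $\Lambda$ and $\Gamma$, then there are a homomorphism $\rho\colon\Lambda\to G$ and a measurable map $\Phi\colon\Sigma\to G$ with $\Phi(\lambda\sigma g)=\rho(\lambda)\Phi(\sigma)g$ almost everywhere.
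Take $G=\comm(\Gamma)$.
After translating $\Phi$ and conjugating $\rho$, we may assume that $\Sigma_0=\Phi^{-1}(1)$ has positive measure.
The argument applied to $\Psi$ above shows that $\Sigma_0$ has finite measure, that $K=\ker\rho$ is finite, and that $\Gamma_0=\Gamma\cap\rho(\Lambda)$ has finite index in both $\Gamma$ and $\rho(\Lambda)$.

(iii) Neither group has a non-trivial finite normal subgroup, so by (ii) they have isomorphic finite index subgroups.
A finite index subgroup of $B(m,n)$ contains $B(2,n)$ and thus has exponent exactly $n$.
Hence $n=n'$.
By Lemma \ref{lem-extend} the two groups are isomorphic, and their abelianizations give $m=m'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-oe}]
By \cite[Section 3]{furman-oer}, there is an ergodic coupling $\Sigma$ such that the given actions are those of $\Gamma$ on $\Lambda\backslash\Sigma$ and of $\Lambda$ on $\Sigma/\Gamma$.
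If the actions are OE, these two quotients can be taken to have equal measure.
Keep the notation from the proof of (ii), and put $\Lambda_0=\rho^{-1}(\Gamma)$.
This group acts on $\Sigma_0$ by $\sigma\mapsto\lambda\sigma\rho(\lambda)^{-1}$.
By ergodicity, $\Phi$ takes its values in $\rho(\Lambda)\Gamma$.
Hence the action of $\Lambda$ is induced from that of $\Lambda_0$ on $\Sigma_0$, and the action of $\Gamma$ is induced from that of $\Gamma_0\simeq\Lambda_0/K$ on $K\backslash\Sigma_0$.
The two actions are thus virtually conjugate.

In case (a), ergodicity of $\Gamma_0$ forces $\Gamma_0=\Gamma$.
Equality of the two measures then reads $1/|K|=[\Lambda:\Lambda_0]$.
So $\rho$ is an isomorphism onto $\Gamma$, and the actions are conjugate.
In case (b), Theorem \ref{thm-me} (i) gives an equivariant map $\Phi\colon\Sigma\to\aut(B)$.
By ergodicity its values lie in one coset $B\alpha=\alpha B$.
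The set $\Phi^{-1}(\alpha)$ is a common fundamental domain, and it conjugates the two actions along $\alpha$.
\end{proof}

\subsection*{Concluding remarks}

Finite generation of $\Gamma$ was used only to make $\comm(\Gamma)$ countable, and Theorem \ref{thm-cocycle} applies to every infinite subgroup of $B(m,n)$.
We have not estimated $n_0$.
Our proof does not reach the smallest odd exponents for which $B(m,n)$ is known to be infinite.
Nor does it cover even exponents, for which (O6) fails.
The question of \cite{ds} is not settled here in those cases.

\begin{thebibliography}{99}

\bibitem{adian}
S. I. Adian, Random walks on free periodic groups, {\it Math. USSR-Izv.} {\bf 21} (1983), 425--434.

\bibitem{ar}
C. Anantharaman-Delaroche and J. Renault, {\it Amenable groupoids}, Monogr. Enseign. Math. 36, Geneva, 2000.

\bibitem{atabekyan}
V. S. Atabekyan, On subgroups of free Burnside groups of odd exponent $n\geq 1003$, {\it Izv. Math.} {\bf 73} (2009), 861--892.

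\bibitem{ck}
I. Chifan and Y. Kida, OE and $W^*$ superrigidity results for actions by surface braid groups, {\it Proc. Lond. Math. Soc.} {\bf 111} (2015), 1431--1470.

\bibitem{ds}
M. Donoso-Echenique and E. Silva, Free Burnside groups of large odd exponent have cost 1, preprint (2026), arXiv:2608.20472.

\bibitem{drutu-sapir}
C. Dru\c{t}u and M. Sapir, Tree-graded spaces and asymptotic cones of groups, {\it Topology} {\bf 44} (2005), 959--1058.

\bibitem{fk}
C. Feldkamp and S. Kionke, On upper bounds for the first $\ell^2$-Betti number, {\it Proc. Amer. Math. Soc.} {\bf 151} (2023).

\bibitem{furman-mer}
A. Furman, Gromov's measure equivalence and rigidity of higher rank lattices, {\it Ann. of Math.} {\bf 150} (1999), 1059--1081.

\bibitem{furman-oer}
A. Furman, Orbit equivalence rigidity, {\it Ann. of Math.} {\bf 150} (1999), 1083--1108.

\bibitem{gh}
V. Guirardel and C. Horbez, Measure equivalence rigidity of ${\rm Out}(F_N)$, arXiv:2103.03696.

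\bibitem{haagerup}
U. Haagerup, A new look at $C^*$-simplicity and the unique trace property of a group, in {\it Operator algebras and applications}, Abel Symp. 12, Springer, 2016.

\bibitem{hh}
C. Horbez and J. Huang, Measure equivalence rigidity among the Higman groups, arXiv:2206.00884.

\bibitem{ivanov}
S. V. Ivanov, On subgroups of free Burnside groups of large odd exponent, {\it Illinois J. Math.} {\bf 47} (2003), 299--304.

\bibitem{kennedy}
M. Kennedy, An intrinsic characterization of $C^*$-simplicity, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 53} (2020), 1105--1119.

\bibitem{kida-mer}
Y. Kida, Measure equivalence rigidity of the mapping class group, {\it Ann. of Math.} {\bf 171} (2010), 1851--1901.

\bibitem{kida-ama}
Y. Kida, Rigidity of amalgamated free products in measure equivalence, {\it J. Topol.} {\bf 4} (2011), 687--735.

\bibitem{kida-exa}
Y. Kida, Examples of amalgamated free products and coupling rigidity, {\it Ergodic Theory Dynam. Systems} {\bf 33} (2013), 499--528.

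\bibitem{ol}
A. Yu. Ol'shanskii, {\it Geometry of defining relations in groups}, Kluwer, Dordrecht, 1991.

\bibitem{oo}
A. Yu. Olshanskii and D. V. Osin, $C^*$-simple groups without free subgroups, {\it Groups Geom. Dyn.} {\bf 8} (2014), 933--983.

\bibitem{osajda}
D. Osajda, Group cubization, {\it Duke Math. J.} {\bf 167} (2018), 1049--1055.

\bibitem{ozawa}
N. Ozawa, Solid von Neumann algebras, {\it Acta Math.} {\bf 192} (2004), 111--117.

\bibitem{popa}
S. Popa, Cocycle and orbit equivalence superrigidity for malleable actions of $w$-rigid groups, {\it Invent. Math.} {\bf 170} (2007), 243--295.

\end{thebibliography}

\end{document}
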